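\documentclass[12pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[margin=1.15in]{geometry}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\fol}{\mathcal{F}}
\newcommand{\area}{\mathcal{A}}
\newcommand{\Jac}{\mathcal{L}}
\newcommand{\MM}{\mathsf{M}}
\newcommand{\DD}{\mathsf{D}}
\newcommand{\II}{\mathsf{I}}
\newcommand{\bs}{\mathbf{s}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\arccosh}{arccosh}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem*{question}{Question}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\title[Minimal hypersurfaces of unbounded topology]{Embedded minimal hypersurfaces of unbounded topology and volume in every round sphere}
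\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every round sphere of dimension at least three contains smooth closed embedded minimal hypersurfaces of infinitely many homotopy types and of arbitrarily large volume. This answers, in all dimensions, a question going back to Hsiang. More precisely, for every $N\geq2$ the equator with multiplicity $N$ is a limit of embedded minimal connected sums of copies of $\Sp^1\times\Sp^{n-1}$. A similar statement holds for Clifford hypersurfaces and for isoparametric hypersurfaces of Ferus--Karcher--M\"unzner type. The examples are unions of leaves of a singular Riemannian foliation. They are found by maximizing a reduced area function and applying a Principle of Symmetric Criticality. We also obtain closed embedded self-shrinkers of arbitrarily large entropy in every dimension at least two.
\end{abstract}

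\maketitle

\section{Introduction}

Lawson \cite{Lawson} proved in 1970 that the round $\Sp^3$ contains closed embedded minimal surfaces of every genus. In higher dimensions most known examples are isoparametric, or are obtained from an ordinary differential equation by the method of Hsiang and Lawson \cite{HL}. Among them are the non-equatorial hyperspheres of Hsiang \cite{Hsiang83} and Tomter \cite{Tomter}, Hsiang's infinitely many congruence classes in each dimension \cite{Hsiang87}, and the hypertori of Carlotto and Schulz \cite{CS}. Very recently, Qin, Wang and Zhou \cite{QWZ} reported non-equatorial hyperspheres in all the remaining dimensions.

In a fixed dimension these constructions give only finitely many topological types. Whether $\Sp^{n+1}$ contains closed embedded minimal hypersurfaces of infinitely many topological types is a question that goes back to Hsiang. For $\Sp^4$ it was answered by Kapouleas and Zou \cite{KZ}, who doubled the equator, and T.~Wang \cite{Wang} has since found embedded minimal circle bundles in $\Sp^4$. To our knowledge the question has remained open for spheres of dimension five and higher. One may also ask whether the volumes of such hypersurfaces are bounded. In ambient dimension at most seven they are not, by the min-max theorem of Stevens and Sun \cite{SS}. In higher dimensions min-max hypersurfaces may be singular.

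Corro, Fern\'andez and Perales \cite{CFP} used singular Riemannian foliations as symmetries for Yamabe type equations. For functions that are constant along the leaves, the analysis is governed by the codimension of the leaves, and a Principle of Symmetric Criticality turns foliated critical points into solutions. We apply this idea to the area functional.

For $k\geq2$ let $X^k_g$ be the connected sum of $g$ copies of $\Sp^1\times\Sp^{k-1}$. We consider the following minimal hypersurfaces $M_0$ of the unit sphere $\Sp^{n+1}$. Each comes with an integer $k\geq2$ and a closed manifold $P$ of dimension $n-k$.
\begin{enumerate}[(I)]
\item $M_0$ is an equator, $k=n$, and $P$ is a point.
\item $M_0=\Sp^k(\sqrt{k/n})\times\Sp^a(\sqrt{a/n})$ with $a=n-k\geq1$, and $P=\Sp^a$.
\item $M_0\subset\Sp^{2l-1}$ is the minimal isoparametric hypersurface given by a Clifford system $P_0,\dots,P_k$ on $\R^{2l}$ with $l\geq k+2$ (see \cite{FKM}), and $P$ is the focal manifold $\{x\mid\langle P_ix,x\rangle=0\text{ for all }i\}$.
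\end{enumerate}

\begin{theorem}\label{T:main}
Let $M_0$, $k$ and $P$ be as in {\rm(I)}, {\rm(II)} or {\rm(III)}, and let $N\geq2$. For every sufficiently large integer $m$ there is a smooth closed embedded minimal hypersurface $M_{N,m}\subset\Sp^{n+1}$ diffeomorphic to
\[
X^k_g\times P,\qquad g=(N-1)(2m-1).
\]
As $m\to\infty$, these hypersurfaces converge as varifolds to $M_0$ with multiplicity $N$.
\end{theorem}

\begin{remark}
Take $N=2^j+1$ in case (I). It follows that the set of $g$ for which $X^n_g$ embeds minimally in $\Sp^{n+1}$ has density one, and that it contains all large odd integers.
\end{remark}

Since $b_{k-1}(X^k_g\times P)\geq g$, and $k$ can be any integer from $2$ to $n$, both questions above are settled in all dimensions.

\begin{corollary}\label{C:Hsiang}
Let $n\geq2$, $1\leq j\leq n-1$ and $K>0$. Then $\Sp^{n+1}$ contains a smooth closed connected embedded minimal hypersurface whose $j$-th Betti number and whose volume both exceed $K$. In particular, infinitely many homotopy types occur.
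\end{corollary}

Theorem~\ref{T:main} comes from a result on weighted area, Theorem~\ref{T:weighted} below, which also applies to the Gaussian weight.

\begin{corollary}\label{C:shrinkers}
Let $k\geq2$ and $N\geq2$. For all large $m$ there is a closed embedded self-shrinker in $\R^{k+1}$ diffeomorphic to $X^k_{(N-1)(2m-1)}$. As $m\to\infty$ these converge to the round self-shrinking sphere with multiplicity $N$. In particular, the entropies of closed embedded self-shrinkers in $\R^{k+1}$ are unbounded.
\end{corollary}

The closest earlier work is on doublings and stackings of surfaces. Modelling the sheets on singular solutions of the Jacobi equation and matching them with catenoids is the Linearized Doubling method of Kapouleas \cite{Kap}. Case (I) with $n=N=2$ is due to him. Kapouleas and McGrath \cite{KM} extended the method to general three-manifolds. They doubled the self-shrinking two-sphere, and obtained the area expansion of which Lemma~\ref{L:area} is an analogue. Doublings in cases (II) and (III) with $k=2$ should also be within reach of their theory. Stackings of many sheets were constructed by Wiygul \cite{Wiygul} for the Clifford torus in $\Sp^3$, by Carlotto, Schulz and Wiygul \cite{CSW} for the disc, and by Shao and Zou \cite{SZ} for the self-shrinking plane. Chu and Stern \cite{ChuStern} locate the necks of doublings in three-manifolds through an interaction energy. We borrow ideas from these papers, but our proof does not use their theorems.

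Our hypersurfaces consist of $N$ sheets, and consecutive sheets are joined along $m$ leaves of codimension two in $M_0$. Because of this codimension the foliated Green function is logarithmic for every $n$, and the necks are exponentially small in $m$. All estimates may therefore lose powers of $m$. The positions of the necks are found by maximizing area, so no balancing equations have to be solved. This is what allows us to treat all $n$ and $N$ together.

All our examples have large first Betti number, which leaves the following open.

\begin{question}
For $n\geq4$, does $\Sp^{n+1}$ contain simply connected closed embedded minimal hypersurfaces of infinitely many homotopy types?
\end{question}

Section~\ref{S:proof} states the main ingredients and deduces Theorem~\ref{T:main} from them. Section~\ref{S:foliations} treats the foliations and symmetric criticality. In Section~\ref{S:approx} we build approximate solutions, and in Section~\ref{S:linear} we invert the linearized operator. Section~\ref{S:variational} proves the variational principle and ends with the proofs of two auxiliary lemmas.

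\section{Proof of Theorem \ref{T:main}}\label{S:proof}

\subsection{The foliations}
A \emph{singular Riemannian foliation} is a partition of a Riemannian manifold into submanifolds, the \emph{leaves}, with two properties. The tangent spaces of the leaves are spanned by smooth vector fields tangent to all leaves, and a geodesic that meets one leaf orthogonally does so with every leaf it meets. We allow the leaves to be disconnected.

We reduce in two steps. A foliation of $\Sp^{n+1}$ with generic leaf $P$ turns the problem into a weighted one on $\Sp^k\times\R$. Then we write
\[
\Sp^k=\{(z,x')\in\C\times\R^{k-1}\mid |z|^2+|x'|^2=1\},\qquad |z|=\sin t,\quad t\in[0,\pi/2],
\]
and use the foliation $\fol$ of $\Sp^k$ by the level sets of $z$. The map $(z,x')\mapsto(z,|x'|)$ identifies its leaf space isometrically with a closed hemisphere of $\Sp^2$. On foliated functions, for $t<\pi/2$,
\begin{equation}\label{E:basic}
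\Delta=\Delta_{\Sp^2}+(k-2)\langle\nabla\log\cos t,\nabla\,\cdot\,\rangle .
\end{equation}
Given $m\geq2$, we call an object \emph{invariant} if it is foliated and is preserved by $z\mapsto\bar z$ and $z\mapsto e^{2\pi i/m}z$. Invariant functions on $\Sp^k$ are orthogonal to the linear functions.

\subsection{Variational setting}
Give $\Sp^k\times\R$ the product metric, and let $h$ be the coordinate on $\R$. Let $f(h)$ be smooth near $0$, with
\begin{equation}\label{E:f}
f(0)=f'(0)=0,\qquad k\leq\lambda:=f''(0)<2k+2 .
\end{equation}
For a closed hypersurface $\Sigma$ near $\Sp^k\times\{0\}$ with unit normal $\nu$, put
\[
\area(\Sigma)=\int_\Sigma e^{-f},\qquad H_f=\operatorname{div}_\Sigma\nu-\langle\nabla f,\nu\rangle .
\]
The first variation of $\area$ along a vector field $V$ is $\int_\Sigma H_f\langle V,\nu\rangle e^{-f}$. We call $\Sigma$ \emph{$f$-minimal} if $H_f=0$. The linearization of $H_f$ under normal variations is $-\Jac$, where
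\[
\Jac=\Delta_\Sigma-\langle\nabla f,\nabla_\Sigma\,\cdot\,\rangle+|\mathrm{II}|^2+\operatorname{Ric}(\nu,\nu)+\nabla^2f(\nu,\nu).
\]
The slice $\Sp^k\times\{0\}$ is $f$-minimal, and on it $\Jac=\Delta+\lambda$. Recall that the three smallest eigenvalues of $-\Delta$ on $\Sp^k$ are $0$, $k$ and $2k+2$.

\subsection{Main ingredients and proof of Theorem \ref{T:main}}
The first ingredient is a form of the principle of Hsiang--Lawson \cite{HL} and Palais \cite{Palais} which, as in \cite{CFP}, needs no group.

\begin{theorem}[Principle of Symmetric Criticality]\label{T:PSC}
In each of the cases {\rm(I)--(III)} there are a function $f$ satisfying \eqref{E:f}, a neighborhood $U$ of $M_0$, and a trivial fibre bundle $\Pi\colon U\to\Sp^k\times(-\delta,\delta)$ with fibre $P$, such that $\Pi^{-1}(\Sp^k\times\{0\})=M_0$ and the preimage of every $f$-minimal hypersurface is minimal.
\end{theorem}

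The second ingredient reduces the weighted problem to a function of $N-1$ variables.

\begin{theorem}[Variational Principle]\label{T:VP}
Let $k\geq2$ and $N\geq2$, and let $f$ satisfy \eqref{E:f}. There are a compact cube $Q\subset\R^{N-1}$ and a continuous function $\Lambda\colon Q\to(0,\infty)$, whose only maximum point $\bs_*$ is interior, with the following property. For all large $m$ there is a smooth family $\widehat\Sigma_\bs$, $\bs\in Q$, of closed immersed hypersurfaces of $\Sp^k\times\R$ such that, with $F(\bs)=\area(\widehat\Sigma_\bs)$:
\begin{enumerate}[\rm(a)]
\item $\widehat\Sigma_\bs$ is diffeomorphic to $X^k_{(N-1)(2m-1)}$. Uniformly in $\bs$, it converges to $\Sp^k\times\{0\}$ as $m\to\infty$, in Hausdorff distance and as a varifold with multiplicity $N$.
\item $N|\Sp^k|-F(\bs)=\exp\big(-2m\Lambda(\bs)+o(m)\big)$, uniformly in $\bs$.
\item If $\bs$ is an interior critical point of $F$, then $\widehat\Sigma_\bs$ is $f$-minimal.
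\item If $\bs^m\to\bs_*$, then $\widehat\Sigma_{\bs^m}$ is embedded for large $m$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{T:weighted}
Under the hypotheses of Theorem~\ref{T:VP}, for all large $m$ there is a closed embedded $f$-minimal hypersurface $\Sigma_m$ diffeomorphic to $X^k_{(N-1)(2m-1)}$. These hypersurfaces converge as in Theorem~\ref{T:VP}{\rm(a)}.
\end{theorem}

\begin{proof}
Let $\bs^m$ maximize $F$ on $Q$. By (b), $\Lambda(\bs^m)\geq\Lambda(\bs_*)-o(1)$, so $\bs^m\to\bs_*$. Thus $\bs^m$ is interior for large $m$, and (a), (c) and (d) apply to $\Sigma_m=\widehat\Sigma_{\bs^m}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main}]
Take $f$ and $\Pi$ from Theorem~\ref{T:PSC}, and $\Sigma_m$ from Theorem~\ref{T:weighted}. Then $M_{N,m}=\Pi^{-1}(\Sigma_m)$ is minimal, embedded and diffeomorphic to $\Sigma_m\times P$. Varifold convergence is preserved by taking the product with $P$ and by applying a fixed diffeomorphism.
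\end{proof}

\begin{proof}[Proof of Corollary \ref{C:shrinkers}]
Under the map $(x,h)\mapsto\sqrt{2k}\,e^hx$, the Gaussian area $\int e^{-|y|^2/4}$ becomes a constant multiple of $\area$ with $f(h)=\frac k2(e^{2h}-1)-kh$. Here $\lambda=2k$, so Theorem~\ref{T:weighted} applies. The entropy is at least the normalized Gaussian area, which tends to $N$ times that of the sphere.
\end{proof}

\section{Foliations and symmetric criticality}\label{S:foliations}

\begin{lemma}\label{L:PSC}
Let $\pi\colon U\to B$ be a Riemannian submersion. Suppose that a positive function $W$ on $B$ satisfies
\[
\Delta(\varphi\circ\pi)=\big(\Delta\varphi+\langle\nabla\log W,\nabla\varphi\rangle\big)\circ\pi\qquad\text{for all smooth }\varphi.
\]
If a hypersurface $\Sigma\subset B$ is critical for $\int_\Sigma W$, then $\pi^{-1}(\Sigma)$ is minimal.
\end{lemma}

\begin{proof}
Let $\varphi$ be a local signed distance to $\Sigma$. Criticality means that $\Delta\varphi+\langle\nabla\log W,\nabla\varphi\rangle$ vanishes on $\Sigma$. The function $\varphi\circ\pi$ has unit gradient, so its Laplacian is the mean curvature of its level sets.
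\end{proof}

In case (II), let $\pi\colon\Sp^{n+1}\to\R^{k+1}$ consist of the first $k+1$ coordinates, and put $q=1$.

In case (III), the $P_i$ are symmetric matrices with $P_iP_j+P_jP_i=2\delta_{ij}\mathrm{Id}$, and hence are traceless. Put $\pi_i(x)=\langle P_ix,x\rangle$, $q=4$ and $a=l-k-1\geq1$. Radeschi \cite{Radeschi} showed that $\pi$ maps onto the closed unit ball and that its fibres form a singular Riemannian foliation, in general not homogeneous. The hypersurfaces $\{|\pi|=\text{const}\}$ form the isoparametric family of \cite{FKM}.

In both cases $P=\pi^{-1}(0)$, and direct differentiation gives
\begin{equation}\label{E:pi}
\langle\nabla\pi_i,\nabla\pi_j\rangle=q(\delta_{ij}-\pi_i\pi_j),\qquad\Delta\pi_i=-q(k+a+1)\pi_i .
\end{equation}

\begin{proof}[Proof of Theorem \ref{T:PSC}]
Write the points of $\Sp^{k+1}$ as $(\cos\beta\cdot x,\sin\beta)$ with $x\in\Sp^k$. If $dh=d\beta/\cos\beta$, the round metric is $\cos^2\beta\,(g_{\Sp^k}+dh^2)$. In case (I) take $h=0$ at $\beta=0$. Then area equals $\area$ with $f=k\log\cosh h$, and $\lambda=k$.

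In cases (II) and (III), identify the open unit ball with the hemisphere $B=\{\beta>0\}$ through $y=\cos\beta\cdot x$, and let $W=\sin^a\beta$. On $B$ we have
\[
\langle\nabla y_i,\nabla y_j\rangle=\delta_{ij}-y_iy_j,\qquad\Delta y_i+\langle\nabla\log W,\nabla y_i\rangle=-(k+a+1)y_i .
\]
By \eqref{E:pi} and the chain rule, Lemma~\ref{L:PSC} applies to $\pi$ over $B$, once the metric of $\Sp^{n+1}$ is multiplied by $q$. As a proper submersion onto a ball, $\pi$ is a trivial bundle over $B$.

In the product metric, $\int_\Sigma W$ is the area with weight $\cos^k\beta\sin^a\beta$. This weight is critical where $\tan^2\beta=a/k$, which is the level of $M_0$. Put $h=0$ there, and let $e^{-f}$ be the weight divided by its value at $h=0$. Then
\[
f''(0)=\cos^2\beta\,(k\sec^2\beta+a\csc^2\beta)=2k ,
\]
so \eqref{E:f} holds.
\end{proof}

\section{Approximate solutions}\label{S:approx}

From now on $k$, $f$ and $N$ are fixed and $m$ is large. The letters $C$ and $c$ denote positive constants independent of $m$ and $\bs$, and the symbols $O(\cdot)$ and $o(\cdot)$ are uniform in $\bs$. We write
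\[
X\lesssim Y\qquad\text{if}\qquad|X|\leq m^CY .
\]
Constants in derivative estimates may depend on the order of the derivative.

\subsection{The limit problem}
For functions of $t$, the equation $(\Delta+\lambda)\varphi=0$ reads
\begin{equation}\label{E:ODE}
(\varpi\varphi')'=-\lambda\varpi\varphi,\qquad\varpi(t)=\sin t\cos^{k-2}t .
\end{equation}
Let $\varphi_0$ and $\varphi_1$ be the regular solutions with $\varphi_0(0)=\varphi_1(\pi/2)=1$ and $\varphi_0'(0)=\varphi_1'(\pi/2)=0$.

\begin{lemma}\label{L:ODE}
The function $\varphi_0$ has a first zero $t_0\leq\pi/2$, the function $\varphi_1$ has a last zero $t_1>0$, and $t_1<t_0$. On $(t_1,t_0)$ we have $\varphi_0'<0<\varphi_1'$.
\end{lemma}

\begin{proof}
By \eqref{E:ODE}, $\varpi\varphi'$ decreases wherever $\varphi>0$. This gives the signs of the derivatives. If $\varphi_1$ had no zero, then $\varpi\varphi_1'\geq c$ near $0$. Since $1/\varpi$ is not integrable there, $\varphi_1$ would tend to $-\infty$, a contradiction. The same argument applies to $\varphi_0$ if $k\geq3$. If $k=2$, use $\lambda\geq2$ and Sturm comparison with $\cos t$.

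Suppose that $t_0\leq t_1$. Extend $\varphi_0|_{[0,t_0]}$ and $\varphi_1|_{[t_1,\pi/2]}$ by zero. Some nontrivial combination of them has mean zero on $\Sp^k$. It is orthogonal to the linear functions and has Rayleigh quotient $\lambda$. This contradicts $\lambda<2k+2$.
\end{proof}

The constant $c_0=\varpi(\varphi_0\varphi_1'-\varphi_0'\varphi_1)$ is therefore positive. For $s\in(t_1,t_0)$ and $t\in[0,\pi/2]$ put
\[
G(t,s)=c_0^{-1}\cos^{k-2}s\;\varphi_0(\min\{t,s\})\,\varphi_1(\max\{t,s\})>0,\qquad\gamma(s)=G(s,s).
\]
The function $G(\cdot,s)$ solves \eqref{E:ODE} away from $s$, and its derivative jumps by $1/\sin s$ at $s$. Since $\varphi_1/\varphi_0$ is increasing on $(t_1,t_0)$, on this interval we have
\begin{equation}\label{E:GG}
G(s,s')\,G(s',s)\geq\gamma(s)\gamma(s').
\end{equation}
The function $\gamma$ is analytic and positive, and it tends to $0$ at $t_1$ and $t_0$. So there are a compact interval $I\subset(t_1,t_0)$ and an interior point $s_*$ of $I$ which is the only maximum point of $\gamma|_I$. Set
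\[
Q=I^{N-1},\qquad\bs_*=(s_*,\dots,s_*),\qquad\mu=1-\cos(\pi/N).
\]
For $\bs=(s_1,\dots,s_{N-1})\in Q$, let $\MM^\infty(\bs)$ be the tridiagonal matrix with entries
\[
\MM^\infty_{jj}=\gamma(s_j),\qquad\MM^\infty_{j,j\pm1}=-\tfrac12G(s_j,s_{j\pm1}).
\]
It is conjugate to the symmetric matrix $\mathsf S$ with the same diagonal and with off-diagonal entries $-\frac12\big(G(s_j,s_{j+1})G(s_{j+1},s_j)\big)^{1/2}$. Let $\Lambda(\bs)$ be its smallest eigenvalue.

\begin{lemma}\label{L:Lambda}
The only maximum point of $\Lambda$ on $Q$ is $\bs_*$, and $\Lambda(\bs_*)=\mu\gamma(s_*)$.
\end{lemma}

\begin{proof}
Let $e_j=\sin(j\pi/N)$, so that $e_j-\frac12(e_{j-1}+e_{j+1})=\mu e_j$. At $\bs_*$ this is a positive eigenvector, and the Perron--Frobenius theorem gives $\Lambda(\bs_*)=\mu\gamma(s_*)$. For general $\bs$ put $v_j=e_j/\sqrt{\gamma(s_j)}$. By \eqref{E:GG},
\[
\langle\mathsf Sv,v\rangle\leq\sum e_j^2-\sum e_je_{j+1}=\mu\sum\gamma(s_j)v_j^2\leq\mu\gamma(s_*)|v|^2 .
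\]
The last inequality is strict unless $\bs=\bs_*$.
\end{proof}

We shrink $I$ so that $\Lambda>0$ on $Q$.

\subsection{Foliated Green functions}
For $\bs\in Q$ and $1\leq j\leq N-1$, let $\Gamma_j$ be the union of the $m$ leaves
\[
\{z=e^{i\pi(j+2p)/m}\sin s_j\},\qquad p=1,\dots,m .
\]
This set is invariant. Distinct leaves of $\Gamma_j\cup\Gamma_{j+1}$ are at distance at least $c/m$ from each other. Let $d_j$ be the distance to $\Gamma_j$, let $\delta_{\Gamma_j}$ be the $(k-2)$-dimensional Hausdorff measure on $\Gamma_j$, and let $\omega_j\in[cm,Cm]$ be its mass. By \eqref{E:f} there is a unique invariant solution $\Phi_j$ of
\[
(\Delta+\lambda)\Phi_j=2\pi\delta_{\Gamma_j}\qquad\text{on }\Sp^k .
\]
The next lemma is proved in Section~\ref{SS:aux}.

\begin{lemma}\label{L:Green}
For $|i-j|\leq1$ there are numbers $b_{ji}$, smooth in $\bs$, such that the following hold.
\begin{enumerate}[\rm(a)]
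\item On $\Sp^k\smallsetminus\Gamma_j$ we have, uniformly, $\Phi_j=\log d_j+mG(t,s_j)+o(m)$. Moreover $\nabla^p\Phi_j\lesssim d_j^{-p}$ for $p\geq1$.
\item On $\{d_j\leq c/m\}$ we have $\nabla^p(\Phi_i-\delta_{ij}\log d_j-b_{ji})\lesssim d_j^{1/2-p}$ for $p\geq0$.
\item $b_{ji}=mG(s_j,s_i)+o(m)$, $\ \partial_\bs b_{ji}\lesssim1$, and $\omega_jb_{ji}=\omega_ib_{ij}$.
\item Let $e^{-Cm}\leq\varrho\leq1$. If $v\in C^2(\Sp^k)$ is invariant and $|(\Delta+\lambda)v|\leq\sum_j\max\{d_j,\varrho\}^{-2}$, then $v\lesssim1$.
\end{enumerate}
\end{lemma}

\subsection{The sizes of the necks}
Let $\MM$ be the tridiagonal matrix with $\MM_{jj}=b_{jj}$ and $\MM_{j,j\pm1}=-\frac12b_{j,j\pm1}$. It is self-adjoint for $\langle x,y\rangle_\omega=\sum\omega_jx_jy_j$, and $\MM=m\MM^\infty+o(m)$. In particular $\MM_{j,j\pm1}\leq-cm$.

\begin{lemma}\label{L:tau}
There is a unique $\tau\in(0,\infty)^{N-1}$ such that
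\begin{equation}\label{E:match}
(\MM\tau)_j=\ell_j\tau_j,\qquad\text{where }\ell_j=\log(2/\tau_j).
\end{equation}
It depends smoothly on $\bs$. With $\DD=\operatorname{diag}(\ell_j)$ and $\eps=\tau_1$, we have
\[
\MM-\DD\geq0,\qquad c\eps\leq\tau_j\leq C\eps,\qquad\ell_j=m\Lambda(\bs)+o(m),\qquad\partial_\bs\tau_j\lesssim\eps .
\]
\end{lemma}

\begin{proof}
The solutions of \eqref{E:match} are the critical points of
\[
\langle\MM\tau,\tau\rangle_\omega+\sum\omega_j\tau_j^2\big(\log(\tau_j/2)-\tfrac12\big).
\]
In the variables $\tau_j^2$ this function is strictly convex, because the off-diagonal entries of $\MM$ are nonpositive. It is coercive on the closed orthant, and its inward derivative at the boundary is $-\infty$. So it has exactly one critical point in the open orthant.

The matrix $\MM-\DD$ has the positive null vector $\tau$. By Perron--Frobenius its smallest eigenvalue is $0$. Hence the smallest eigenvalue of $\MM$, which is $m\Lambda(\bs)+o(m)$, lies between $\min\ell_j$ and $\max\ell_j$.

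Equation \eqref{E:match} at an index where $\tau_j$ is largest gives $\min\ell_j\geq-Cm$. Then \eqref{E:match} at any index gives $cm\,\tau_{j\pm1}/\tau_j\leq b_{jj}-\ell_j\leq Cm$. Thus the $\tau_j$ are comparable and the $\ell_j$ differ by $O(1)$. This proves the formula for $\ell_j$.

The linearization of \eqref{E:match} in $\tau$ is $\MM-\DD+\II\geq\II$. So $\tau$ is smooth in $\bs$, and $(\MM-\DD+\II)\partial_\bs\tau=-(\partial_\bs\MM)\tau$ gives the last bound.
\end{proof}

In particular $e^{-Cm}\leq\eps\leq e^{-cm}$. Hence $\log\eps\lesssim1$, and $X\lesssim\eps^\delta$ with $\delta>0$ implies $X\to0$.

\subsection{The initial hypersurfaces}
Put $\tau_0=\tau_N=0$, omit all terms containing these factors, and define
\[
u_i=\tau_{i-1}\Phi_{i-1}-\tau_i\Phi_i\quad(1\leq i\leq N),\qquad\kappa_j=\tfrac12(\tau_{j-1}b_{j,j-1}-\tau_{j+1}b_{j,j+1}).
\]
Then $\kappa_j\lesssim\eps$ and $\partial_\bs\kappa_j\lesssim\eps$. By \eqref{E:match} and Lemma~\ref{L:Green}(b), near $\Gamma_j$ we have
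\begin{equation}\label{E:expand}
u_{j+1}=\kappa_j+\tau_j\log\frac{2d_j}{\tau_j}+E_+,\qquad u_j=\kappa_j-\tau_j\log\frac{2d_j}{\tau_j}+E_-,
\end{equation}
with $\nabla^pE_\pm\lesssim\eps d_j^{1/2-p}$.

Let $\rho=\eps^{1/2}$. On $\{\tau_j\leq d_j\leq\rho\}$ replace $u_{j+1}$ and $u_j$ by
\[
\kappa_j+\tau_j\arccosh(d_j/\tau_j)\qquad\text{and}\qquad\kappa_j-\tau_j\arccosh(d_j/\tau_j),
\]
respectively. On $\{\rho\leq d_j\leq2\rho\}$ interpolate by a fixed cutoff function of $d_j/\rho$. Call the resulting functions $\tilde u_i$. The \emph{$i$-th sheet} is the graph of $\tilde u_i$ over the complement of the tubes $\{d_j<\tau_j\}$ with $j\in\{i-1,i\}\cap\{1,\dots,N-1\}$. On this sheet we let $r$ be the minimum of these $d_j$.

The sheets fit together to form a smooth closed invariant immersed hypersurface $\Sigma_\bs$, which depends smoothly on $\bs$. We orient it so that $\langle\nu,\partial_h\rangle$ has sign $(-1)^i$ on the $i$-th sheet.

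The part $\{r\leq\rho\}$ consists of the \emph{necks}. Take polar coordinates $(r,\theta)$ in the leaf space about a leaf of $\Gamma_j$, with $\theta=0$ in the direction of increasing $t$. The corresponding neck is the union of the leaves over the catenoid
\[
r=\tau_j\cosh\xi,\qquad h=\kappa_j+\tau_j\xi,\qquad|\xi|\leq T_j:=\arccosh(\rho/\tau_j).
\]
An invariant function on the necks along $\Gamma_j$ is a single function of $(\xi,\theta)$, even in $\theta$.

\begin{lemma}\label{L:topology}
$\Sigma_\bs$ is diffeomorphic to $X^k_{(N-1)(2m-1)}$.
\end{lemma}

\begin{proof}
The leaf $\{z=e^{i\phi}\sin s\}$ bounds the disc $\{z\in e^{i\phi}[\sin s,1]\}$. For the leaves of $\Gamma_j\cup\Gamma_{j+1}$ these discs are disjoint. So these leaves are unknotted and lie in disjoint balls.

The complement in $\Sp^k$ of a tube about one leaf is $\Sp^1\times\mathbb D^{k-1}$, whose double is $\Sp^1\times\Sp^{k-1}$. Joining two sheets along a leaf therefore amounts to attaching one copy of $\Sp^1\times\Sp^{k-1}$ to both of them by connected sums. Thus $\Sigma_\bs$ arises from $N$ spheres and $(N-1)m$ copies of $\Sp^1\times\Sp^{k-1}$ by connected sums along a connected graph with $2(N-1)m$ edges. This graph has $(N-1)(m-1)$ independent cycles. Since $\Sigma_\bs$ is orientable, each cycle adds one more summand $\Sp^1\times\Sp^{k-1}$.
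\end{proof}

We have $r\geq c\eps$, and $\nabla^p\tilde u_i\lesssim\eps r^{-p}$ where $r\geq\eps^{3/4}$. Hence, for $x\in\Sigma_\bs$, the intrinsic ball of radius $r(x)/10$ about $x$ has uniformly bounded geometry after scaling by $1/r(x)$. Fix $\alpha\in(0,1)$. Let $\|w\|_{p}$ be the supremum over $x$ of the $C^{p,\alpha}$ norm of $w$ on this scaled ball. The values of $w$ are not scaled.

\begin{lemma}\label{L:errors}
The following hold on $\Sigma_\bs$.
\begin{enumerate}[\rm(a)]
\item $\|r^2H_f\|_0\lesssim\eps^{5/4}$ and $\int_{\Sigma_\bs}r^{-2}\lesssim1$.
\item On the necks, $r^2\Jac$ differs from $\Jac_0=\partial_\xi^2+\partial_\theta^2+2\sech^2\xi$ by an operator of norm $\lesssim\eps^{1/2}$ from $\|\cdot\|_2$ to $\|\cdot\|_0$. On $\{r\geq\eps^{3/4}\}$ it differs from $r^2(\Delta+\lambda)$ by such an operator.
\item Let $H_f(w)=H_f-\Jac w+\mathcal Q(w)$ be the weighted mean curvature of the normal graph of $w$. If $\|w\|_2,\|w'\|_2\leq c\eps$, then
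\[
\|r^2(\mathcal Q(w)-\mathcal Q(w'))\|_0\leq C\eps^{-1}(\|w\|_2+\|w'\|_2)\|w-w'\|_2 .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
The pointwise bounds below also hold for scaled derivatives.

(a) The Euclidean catenoid is minimal, so on a neck
\[
\pm H_f=(\Delta d_j-1/d_j)\sech\xi+f'(h)\tanh\xi .
\]
Here $\Delta d_j-1/d_j=O(1)$ by \eqref{E:basic}, $\sech\xi=\tau_j/r$, and $h\lesssim\eps$. Thus $r^2H_f\lesssim\eps\rho$. On $\{r\geq\rho\}$ the equation for a graph gives
\[
\pm H_f=(\Delta+\lambda)\tilde u_i+O\big(|\nabla\tilde u_i|^2(|\nabla^2\tilde u_i|+|\tilde u_i|)+\tilde u_i^2\big).
\]
The last term times $r^2$ is $\lesssim\eps^3/\rho^2+\eps^2\lesssim\eps^2$. The first term vanishes for $r\geq2\rho$. For $\rho\leq r\leq2\rho$, use \eqref{E:expand} and $\arccosh x=\log2x+O(x^{-2})$ to get
\begin{equation}\label{E:transition}
r^2(\Delta+\lambda)\tilde u_i=r^2(\Delta+\lambda)(\tilde u_i-u_i)\lesssim\eps\rho^{1/2}+\eps^3\rho^{-2}\lesssim\eps^{5/4}.
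\end{equation}
Finally, $\int r^{-2}\leq Cm|\log\eps|\lesssim1$.

(b) In the leaf space a neck has the metric $r^2d\xi^2+\sin^2r\,d\theta^2$. The leaf volume and the weight add a bounded drift to $\Jac$, and $r^2|\mathrm{II}|^2=2\sech^2\xi+O(r)$. The remaining zeroth order terms of $\Jac$ are bounded. So the difference has coefficients $O(\rho)$. On $\{r\geq\eps^{3/4}\}$ the scaled coefficients of the difference are $\lesssim\eps^2/r^2+\eps\lesssim\eps^{1/2}$.

(c) On the scaled ball about $x$, the function $r(x)H_f(w)$ is a smooth function of the $2$-jet of $w/r(x)$, with uniform bounds. Apply Taylor's formula and $r\geq c\eps$.
\end{proof}

\begin{lemma}\label{L:area}
$\area(\Sigma_\bs)-N|\Sp^k|+\pi\sum_j\omega_j\tau_j^2\lesssim\eps^{9/4}$.
\end{lemma}

\begin{proof}
In this proof $\approx$ means equality up to an error $\lesssim\eps^{9/4}$. For $R\leq2\rho$ the hypersurface $\{d_j=R\}$ has volume $2\pi R\,\omega_j(1+O(R))$.

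Consider first the part $\{r\geq\rho\}$ of the $i$-th sheet. Its weighted area minus the volume of its projection is $\frac12\int(|\nabla\tilde u_i|^2-\lambda\tilde u_i^2)$, up to an error $\lesssim\eps^3+\eps^4\rho^{-2}$. Integrate by parts. The interior term is $\approx0$ by \eqref{E:transition}. On $\{d_j=\rho\}$ the two adjacent sheets have heights $\kappa_j\pm\tau_jT_j$ and radial derivatives $\pm\tau_j\rho^{-1}(1+O(\eps))$. So the sum over all sheets is
\[
\approx-2\pi\sum_j\omega_j\tau_j^2T_j .
\]

On the necks $e^{-f}-1\lesssim\eps^2$. Hence the weighted area of the necks along $\Gamma_j$, minus twice the volume of $\{d_j\leq\rho\}$, is
\begin{align*}
&\approx4\pi\omega_j\left[\int_{\tau_j}^\rho\Big(\frac{R}{(R^2-\tau_j^2)^{1/2}}-1\Big)R\,dR-\frac{\tau_j^2}2\right]\\
&=2\pi\omega_j\Big[\tau_j^2T_j+\rho(\rho^2-\tau_j^2)^{1/2}-\rho^2\Big]\approx2\pi\omega_j\tau_j^2T_j-\pi\omega_j\tau_j^2 .
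\end{align*}
Adding the two contributions proves the lemma.
\end{proof}

\section{The linearized operator}\label{S:linear}

Fix a smooth nonzero function $\zeta\geq0$ supported in $(-1,1)$, and put $Z=\zeta(\xi)\cos\theta$. Let $Z_j$ be equal to $Z$ on the necks along $\Gamma_j$, and to zero elsewhere. Let $\mathcal X$ be the space of invariant functions $w\in C^{2,\alpha}(\Sigma_\bs)$ such that
\begin{equation}\label{E:orth}
\int Z_j\,w\,d\xi\,d\theta=0,\qquad j=1,\dots,N-1 .
\end{equation}

\begin{proposition}\label{P:linear}
For large $m$ and every invariant $\psi\in C^{0,\alpha}(\Sigma_\bs)$, there is a unique pair $(w,\mathbf c)\in\mathcal X\times\R^{N-1}$ with
\[
r^2\Jac w+\sum_jc_jZ_j=\psi .
\]
It satisfies $\|w\|_2+|\mathbf c|\lesssim\|\psi\|_0$.
\end{proposition}

We need the following fact about the catenoid, which is proved in Section~\ref{SS:aux}.

\begin{lemma}\label{L:cylinder}
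Let $T\geq4$ and $\bar c\in\R$. Let $v$ be a $C^{2,\alpha}$ function on $[-T,T]\times\Sp^1$, even in $\theta$, such that
\[
\|v\|_{C^1}\leq1,\qquad\int Zv=0,\qquad\|\Jac_0v+\bar cZ\|_{C^{0,\alpha}}\leq\eta .
\]
Then $|\bar c|\leq C(\eta+e^{-T})$. Moreover there are $A,B=O(1)$ such that, for $|\xi|\leq T-1$, the function
\[
v-A\tanh\xi-B(\xi\tanh\xi-1)
\]
and its first two derivatives are bounded by $C(T^2\eta+e^{|\xi|-T})$.
\end{lemma}

\begin{proof}[Proof of Proposition \ref{P:linear}]
The operator $(w,\mathbf c)\mapsto r^2\Jac w+\sum c_jZ_j$ is Fredholm of index zero, so it suffices to prove the estimate. Assume that $\|w\|_2+|\mathbf c|=1$, and put
\[
\sigma=\|\psi\|_0+\eps^{1/4},\qquad\varrho=\eps^{3/4}.
\]
We will show that $1\lesssim\sigma$. Since $m^C\eps^{1/4}\to0$, this gives the estimate. Let $w_i$ be the restriction of $(-1)^iw$ to the $i$-th sheet.

\smallskip
\noindent\textbf{Step 1: the necks.}
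By Lemma~\ref{L:errors}(b), on the necks along $\Gamma_j$ we can apply Lemma~\ref{L:cylinder} to a fixed multiple of $(-1)^{j+1}w$, with $\eta\lesssim\sigma$. We have $T_j\lesssim1$ and $e^{|\xi|-T_j}\leq Cr/\rho$. Hence $c_j\lesssim\sigma$, and there are $A_j,B_j=O(1)$ with
\begin{equation}\label{E:inner}
(-1)^{j+1}w-A_j\tanh\xi-B_j(\xi\tanh\xi-1)\lesssim\sigma\qquad\text{for }r\leq2\varrho .
\end{equation}
On $\{\varrho\leq d_j\leq2\varrho\}$ we have $|\xi|=\log d_j+\ell_j+O(\eps^{1/2})$ and $|\tanh\xi|=1+O(\eps^{1/2})$. So there, up to errors $\lesssim\sigma$ in the scaled $C^2$ norm,
\[
w_{j+1}=A_j+B_j(\log d_j+\ell_j-1),\qquad w_j=A_j-B_j(\log d_j+\ell_j-1).
\]

\noindent\textbf{Step 2: the sheets.}
Put $B_0=B_N=0$, and on $\{r\geq\varrho\}$ let
\[
v_i=w_i-(B_{i-1}\Phi_{i-1}-B_i\Phi_i).
\]
By Lemma~\ref{L:errors}(b), $(\Delta+\lambda)v_i\lesssim\sigma r^{-2}$. By Step 1 and Lemma~\ref{L:Green}(b), on $\{\varrho\leq d_j\leq2\varrho\}$ the functions $v_{j+1}$ and $v_j$ differ by $\lesssim\sigma$, in scaled $C^2$, from the respective constants
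\begin{align*}
e_j^+&=A_j+B_j(\ell_j-1-b_{jj})+B_{j+1}b_{j,j+1},\\
e_j^-&=A_j-B_j(\ell_j-1-b_{jj})-B_{j-1}b_{j,j-1}.
\end{align*}
On these annuli interpolate between $v_i$ and the corresponding constant, and extend by that constant to $\{d_j\leq\varrho\}$. This gives an invariant function $\tilde v_i$ on all of $\Sp^k$. Since $\lambda e_j^\pm\lesssim1\leq\sigma\varrho^{-2}$, it satisfies
\[
(\Delta+\lambda)\tilde v_i\lesssim\sigma\sum_j\max\{d_j,\varrho\}^{-2}.
\]
Lemma~\ref{L:Green}(d) gives $\tilde v_i\lesssim\sigma$. In particular $e_j^\pm\lesssim\sigma$.

\smallskip
\noindent\textbf{Step 3: matching.}
We have
\[
\tfrac12(e_j^--e_j^+)=\big((\MM-\DD+\II)B\big)_j ,
\]
and $\MM-\DD+\II\geq\II$ by Lemma~\ref{L:tau}. Hence $B_j\lesssim\sigma$, and then $A_j\lesssim\sigma$. By \eqref{E:inner} and Step 2, $w\lesssim\sigma$ on all of $\Sigma_\bs$. The Schauder estimates on the scaled balls now give
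\[
1=\|w\|_2+|\mathbf c|\leq C(\sup|w|+\|\psi\|_0+|\mathbf c|)\lesssim\sigma .\qedhere
\]
\end{proof}

\section{Variational Principle}\label{S:variational}

We first solve the equation $H_f=0$ up to $N-1$ Lagrange multipliers. Let $\Sigma_\bs(w)$ be the normal graph of an invariant function $w$ with $\|w\|_2\leq c\eps$. For invariant variations $v$ of $w$ supported in the part $\{|\xi|\leq1\}$ of the necks along $\Gamma_j$, the first variation of $\area(\Sigma_\bs(w))$ has the form
\begin{equation}\label{E:J}
\omega_j\int H_f(w)\,v\,J_j(w)\,d\xi\,d\theta .
\end{equation}
Here $J_j(w)$ is the weighted Jacobian of the normal exponential map, integrated over the leaves and divided by $\omega_j$. It depends smoothly on the value of $w$, and on $\{|\xi|\leq1\}$
\begin{equation}\label{E:Jest}
\|r^{-2}J_j(0)-1\|_0\lesssim\eps,\qquad\|r^{-2}(J_j(w)-J_j(w'))\|_0\leq C\eps^{-1}\|w-w'\|_2 .
\end{equation}

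\begin{lemma}\label{L:reduction}
For large $m$ and every $\bs\in Q$ there is a pair $(w,\mathbf c)\in\mathcal X\times\R^{N-1}$, depending smoothly on $\bs$, such that
\begin{equation}\label{E:reduced}
H_f(w)=\sum_jc_j\frac{Z_j}{J_j(w)},\qquad\|w\|_2+|\mathbf c|\lesssim\eps^{5/4}.
\end{equation}
\end{lemma}

\begin{proof}
The equation is equivalent to
\[
r^2\Jac w+\sum c_jZ_j=r^2H_f+r^2\mathcal Q(w)+\sum c_jZ_j\big(1-r^2/J_j(w)\big).
\]
Consider the ball $\|w\|_2+|\mathbf c|\leq\eps^{9/8}$. By Lemma~\ref{L:errors} and \eqref{E:Jest}, on this ball the right hand side has norm $\lesssim\eps^{5/4}$ and Lipschitz constant $\lesssim\eps^{1/8}$. By Proposition~\ref{P:linear} and the contraction principle there is a unique solution in the ball. It satisfies the stated bound, and it is smooth by elliptic regularity.

For nearby values of $\bs$, identify the hypersurfaces $\Sigma_\bs$ by a smooth family of equivariant diffeomorphisms that preserve $(\xi,\theta)$ on $\{|\xi|\leq1\}$. Then \eqref{E:orth} is independent of $\bs$, and the equation in \eqref{E:reduced} is smooth in $(\bs,w,\mathbf c)$. Its linearization in $(w,\mathbf c)$ at the solution is invertible, by the Lipschitz bound. The implicit function theorem and uniqueness give smooth dependence on $\bs$.
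\end{proof}

\begin{proof}[Proof of Theorem \ref{T:VP}]
Take $Q$ and $\Lambda$ as in Lemma~\ref{L:Lambda}, and let $\widehat\Sigma_\bs=\Sigma_\bs(w)$ with $w$ from Lemma~\ref{L:reduction}.

\smallskip
(a) The topology is given by Lemma~\ref{L:topology}. The heights are $\lesssim\eps$, the necks have total area $\lesssim\rho^2$, and outside the necks the slopes of the $N$ sheets tend to zero. Since $\|w\|_2=o(\eps)$, the convergence follows.

\smallskip
(b) For $0\leq\vartheta\leq1$ we have $r^2H_f(\vartheta w)\lesssim\eps^{5/4}$. By the first variation formula,
\[
F(\bs)-\area(\Sigma_\bs)\lesssim\eps^{5/2}\int_{\Sigma_\bs}r^{-2}\lesssim\eps^{5/2}.
\]
Lemmas \ref{L:area} and \ref{L:tau} then give
\[
N|\Sp^k|-F(\bs)=(1+o(1))\,\pi\sum\omega_j\tau_j^2=\exp\big(-2m\Lambda(\bs)+o(m)\big).
\]

(c) The weighted mean curvature of $\widehat\Sigma_\bs$ is supported in the parts $\{|\xi|\leq1\}$ of the necks. We view such a part along $\Gamma_j$ in $\Sp^2\times\R$. Let $Y(\tau,\xi,\theta,w)$ be the point at signed normal distance $w$ from the point $(\xi,\theta)$ of the catenoid of waist radius $\tau$ about a fixed centre. For $|\xi|\leq1$ the map $Y$ is smooth up to $\tau=0$. Our part is obtained from $Y(\tau_j,\xi,\theta,w(\xi,\theta))$ by the vertical translation by $\kappa_j$ and by the rotation of $\Sp^2$ that moves the centre along its meridian to $t=s_j$. Hence its velocity with respect to $s_i$ is
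\[
V_i=\delta_{ij}K+(\partial_{s_i}\kappa_j)\,\partial_h+(\partial_{s_i}\tau_j)\,\partial_\tau Y+(\partial_{s_i}w)\,\partial_wY,
\]
where $K$ is the Killing field of this rotation. Let $\hat\nu$ be the unit normal of $\widehat\Sigma_\bs$. By \eqref{E:J} and \eqref{E:reduced},
\[
\frac{\partial F}{\partial s_i}=\sum_j\omega_jc_j\int Z_j\,\frac{\langle V_i,\hat\nu\rangle}{\langle\partial_wY,\hat\nu\rangle}\,d\xi\,d\theta .
\]
The last term of $V_i$ contributes $\int Z_j\,\partial_{s_i}w\,d\xi\,d\theta$, which is zero by \eqref{E:orth}. The two middle terms are $\lesssim\eps$. Finally, $\langle\partial_wY,\hat\nu\rangle=1+o(1)$ and $\langle K,\hat\nu\rangle=\pm\sech\xi\cos\theta+o(1)$. Therefore
\[
\frac{\partial F}{\partial s_i}=\sum_j\omega_jc_j\Big(\pm\delta_{ij}\,\pi\int\zeta\sech\xi\,d\xi+o(1)\Big).
\]
The matrix in parentheses is invertible for large $m$. So $\mathbf c=0$ at a critical point of $F$.

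\smallskip
(d) Let $\bs=\bs^m\to\bs_*$. Then $b_{ji}=m\gamma(s_*)+o(m)$ and $\ell_j=m\mu\gamma(s_*)+o(m)$. So \eqref{E:match} gives
\[
2\tau_j-\tau_{j-1}-\tau_{j+1}=2\mu\tau_j+o(\eps).
\]
Extend $\tilde u_j$ and $\tilde u_{j+1}$ continuously over $\{d_j<\tau_j\}$ by the constant $\kappa_j$. By Lemma~\ref{L:Green}(a) and \eqref{E:expand}, on all of $\Sp^k$
\[
\tilde u_i=\tau_{i-1}\Phi^*_{i-1}-\tau_i\Phi_i^*+o(m\eps),\qquad\text{where }\Phi_j^*=\log\max\{d_j,\tau_j\}+mG(t,s_*).
\]
Since $d_{j\pm1}\leq\pi$, it follows that
\[
\tilde u_{j+1}-\tilde u_j\geq2\tau_j\big(\log d_j+m\mu G(t,s_*)-o(m)\big)\qquad\text{on }\{d_j\geq\rho\}.
\]
If $d_j\geq1/m$, the bracket is at least $cm$, because $G(\cdot,s_*)$ has a positive minimum. If $\rho\leq d_j\leq1/m$, then $m\mu G(t,s_*)=\ell_j+o(m)$ and $\log d_j\geq-\ell_j/2-C$, so the bracket is again at least $cm$. On $\{d_j\leq\rho\}$ we have $\tilde u_{j+1}\geq\tilde u_j$ by construction. Thus
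\[
\tilde u_1\leq\dots\leq\tilde u_N\ \text{ everywhere},\qquad\tilde u_{j+1}-\tilde u_j\geq cm\eps\ \text{ on }\{d_j\geq\rho\}.
\]
Moreover, the tubes $\{d_j\leq\rho\}$ and $\{d_{j+1}\leq\rho\}$ are disjoint, and each $\tilde u_i$ oscillates by $O(\eps)$ on balls of radius $\eps$.

Suppose that two points of $\Sigma_\bs$ have the same image under the normal displacement by $w$. Their distance in $\Sp^k\times\R$ is $o(\eps)$. By the above, they lie on the same sheet or on the same neck. Scale by $1/\eps$ about one of them. Along a subsequence, that sheet together with the adjoining neck converges smoothly, with multiplicity one, to a hyperplane or to the product of a catenoid with $\R^{k-2}$. The scaled displacement tends to zero in $C^2$. So the two points coincide for large $m$, and $\widehat\Sigma_{\bs^m}$ is embedded.
\end{proof}

\subsection{Proof of auxiliary results}\label{SS:aux}

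\begin{proof}[Proof of Lemma \ref{L:Green}]
Let $\mathcal G(x,y)$ be the kernel of the operator that inverts $\Delta+\lambda$ on the orthogonal complement of the linear functions and vanishes on them. It is symmetric, rotation invariant and smooth off the diagonal. It satisfies $|\nabla^p\mathcal G|\leq C|x-y|^{2-k-p}$, except that the bound is logarithmic when $k=2$ and $p=0$. For $s\in I$ let $L_s=\{z=\sin s\}$, let $d$ be the distance to $L_s$, and put
\[
\Psi_s=2\pi\int_{L_s}\mathcal G(\cdot,y)\,dy .
\]
This function is foliated and independent of $m$, and $(\Delta+\lambda)\Psi_s-2\pi\delta_{L_s}$ is a linear function. The function $\Phi_j$ is the sum of $m$ rotated copies of $\Psi_{s_j}$.

Take normal coordinates on a small fixed disc about $L_s$ in the leaf space. By \eqref{E:basic}, the function $R_s=\Psi_s-\log d$ solves a Dirichlet problem on this disc whose coefficients and boundary values are smooth, also in $s$. The right hand side has $p$-th derivatives $O(d^{-1-p})$, and it is smooth in $s$ with values in $L^{3/2}$. Hence $R_s$ is smooth in $s$ with values in $W^{2,3/2}\subset C^{0,1/2}$. In particular $R_s(0)$ is smooth in $s$. Scaled Schauder estimates give
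\[
|\nabla^p(R_s-R_s(0))|\leq Cd^{1/2-p}.
\]
It follows that, on all of $\Sp^k$, $\Psi_s=\log d+O(1)$ and $|\nabla^p\Psi_s|\leq Cd^{-p}$ for $p\geq1$.

Let $b_{ji}$ be the value of $\Phi_i-\delta_{ij}\log d_j$ on $\Gamma_j$. At distance at least $c/m$ from $L_s$, all derivatives of $\Psi_s$, including those in $s$, are $\lesssim1$ by the bounds on $\mathcal G$. Summing over the leaves gives (b), the derivative bound in (a), and $\partial_\bs b_{ji}\lesssim1$. The symmetry of $\mathcal G$ gives $\omega_jb_{ji}=\omega_ib_{ij}$.

Let $\overline\Psi_s$ be the average of $\Psi_s$ over all rotations of $z$. The hypersurface $\{t=s\}$ has volume $2\pi\sin s\,|L_s|$. Hence $(\Delta+\lambda)\overline\Psi_s$ is $1/\sin s$ times its volume measure, and $\overline\Psi_s=G(t,s)$.

Now $\Phi_j(x)/m$ is a Riemann sum for this average. The leaf nearest to $x$ contributes $\log d_j(x)+O(1)$ to $\Phi_j(x)$. A leaf $p$ steps away from it, $1\leq p\leq m/2$, is at distance at least $cp/m$ from $x$. So, for small $\delta$, the other leaves within distance $\delta$ of $x$ contribute $O(m\delta|\log\delta|)$. The corresponding part of the average is $O(\delta|\log\delta|)$. Once $\Psi_s$ is cut off within distance $\delta$ of $L_s$, the Riemann sums converge uniformly in $x$ and $s$. Letting $m\to\infty$ and then $\delta\to0$ proves (a). The first claim of (c) follows from (a).

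For (d), write $v=\int\mathcal G(\cdot,y)(\Delta+\lambda)v(y)\,dy$. The region where all $d_j\geq c$ contributes $O(1)$. For a leaf $L$ in the remaining region,
\[
\int_L|\mathcal G(x,y)|\,dy\leq C\big(1+|\log\operatorname{dist}(x,L)|\big).
\]
Integrating over the two-dimensional leaf space, we find that each leaf of each $\Gamma_j$ contributes at most $C(1+|\log\varrho|)^2$. Thus $|v|\leq Cm^3$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{L:cylinder}]
Write $v=v_0(\xi)+v_1(\xi)\cos\theta+v_2$, where $v_2$ contains the Fourier modes of order at least two.

We have $v_0''+2\sech^2\xi\,v_0=O(\eta)$. The homogeneous equation has the solutions $\tanh\xi$ and $\xi\tanh\xi-1$, whose Wronskian is one. With $A=v_0'(0)$ and $B=-v_0(0)$, variation of constants gives
\[
|v_0-A\tanh\xi-B(\xi\tanh\xi-1)|\leq CT^2\eta .
\]

Next write $v_1=y\sech\xi$. Then
\[
(y'\sech^2\xi)'=(-\bar c\,\zeta+O(\eta))\sech\xi,
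\]
and $y'\sech^2\xi=O(e^{-T})$ at $\xi=\pm T$. Integration over $[-T,T]$ gives the bound on $\bar c$. Integration from the nearer endpoint then gives $|y'|\sech^2\xi\leq C(e^{-T}+\eta e^{-|\xi|})$. Since $\int Zv=0$, the function $y$ vanishes somewhere in $[-1,1]$. Hence $|v_1|\leq C(\eta+e^{|\xi|-T})$.

Finally let $\mathfrak n(\xi)=\|v_2(\xi,\cdot)\|_{L^2(\Sp^1)}$. Where $\mathfrak n>0$ we have
\[
\mathfrak n''\geq(4-2\sech^2\xi)\,\mathfrak n-C\eta\geq2\mathfrak n-C\eta .
\]
The maximum principle gives $\mathfrak n\leq C(\eta+e^{-T}\cosh\xi)$.

This proves the claimed bound in $L^2(\Sp^1)$ for each $\xi$. Interior elliptic estimates for $\Jac_0$ upgrade it to $C^2$.
\end{proof}

\end{document}
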